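\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dm}{d_{\mathrm m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Martingale dimensions of planar diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every continuous strong Markov process on a subset of the plane, or of a surface, has martingale dimension at most two. No symmetry, Feller property or heat kernel estimate is assumed. More generally, the bound is two on any space that excludes a finite graph as a minor, and one if the excluded graph is planar. These bounds are attained, whereas in $\R^3$ every value, including infinity, occurs.
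\end{abstract}
\maketitle

\section{Introduction}
The martingale dimension of a Markov process counts the independent noises that drive it. It is the least number of martingales $M^1,M^2,\ldots$ in terms of which every square-integrable martingale $N$ of the natural filtration can be written as
\begin{equation}\label{eq:rep}
N_t=N_0+\sum_i\int_0^t\ph^i_s\,dM^i_s .
\end{equation}
The notion goes back to Motoo and Watanabe~\cite{MW} and to Davis and Varaiya~\cite{DV}; see also \cite{Sk}. The solution of a well-posed stochastic differential equation in $\R^d$ has martingale dimension at most $d$. A general diffusion, such as Brownian motion on a fractal, solves no such equation, and its coordinates need not be semimartingales. It is then unclear whether the state space restricts the number of noises at all.

The bounds known on singular spaces concern symmetric diffusions and use their analytic structure. Kusuoka~\cite{Ku} obtained the value one for Sierpinski gaskets, and Hino~\cite{Hi08} for a class containing all nested fractals. Hino later identified the dimension with the rank of a matrix of energy densities~\cite{Hi10} and bounded it by the spectral dimension on Sierpinski carpets~\cite{Hi13}; see also \cite{Hi25}. Under sub-Gaussian heat kernel estimates, finiteness was proved by Eriksson-Bique and Murugan~\cite{EM1}. Chen and Murugan~\cite{CM} then obtained the bound by the spectral dimension, assuming volume doubling, a Poincar\'e inequality and a capacity estimate. We refer to \cite{EM2} for a survey. The earlier result closest to ours concerns Cheeger's analytic dimension: David and Kleiner~\cite{DK} showed that it is at most two on a doubling space with a Poincar\'e inequality whose blow-ups are all topological planes. We know of no earlier proof that an arbitrary diffusion in the plane, even a symmetric one, has finite martingale dimension.

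In this paper, we bound the martingale dimension of \emph{all} diffusions using only the topology of the state space. The largest martingale dimension of a diffusion on $\R^d$ turns out to be
\[
1\quad(d=1),\qquad\qquad 2\quad(d=2),\qquad\qquad \infty\quad(d\ge3).
\]
The obstruction is the absence of graph minors. The martingale dimension is at most two if the state space excludes some finite graph, and at most one if it excludes a planar graph (Theorem~\ref{thm:main}). The same bounds hold for every strongly local regular Dirichlet form. They follow from a statement about semimartingales that does not involve the Markov property (Theorem~\ref{thm:semi}).

The idea is as follows. If there are three noises, some map $f$ into $\R^3$ turns the process into a nondegenerate semimartingale. A maximum principle then produces, near typical points, paths whose images stay in a prescribed cone. This works for cones carrying a positive harmonic function of degree less than two that vanishes on the boundary. A wedge of angle $2\pi/3$ has degree $3/2$, even after finitely many rays are removed. Three such wedges fit around a line like the pages of a book, and we draw arbitrarily large minors in their preimages. The topological step is in the spirit of Moore's triod theorem~\cite{Mo} and of the path lifting arguments of \cite{BJ,DK}. As in \cite{Hi13,EM1,CM}, we normalize a matrix of densities or use the absolute continuity of its image measure, but we take no blow-up.

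Section~2 fixes the terminology. Section~3 contains the key proposition, a maximum principle, and Section~4 uses it to construct minors. The main theorem is proved in Section~5, and Section~6 shows that it is sharp.

\section{Framework}
A \emph{state space} $E$ is a Borel subset of a Polish space. A \emph{diffusion} on $E$ is a time-homogeneous Markov process $(X_t,\PP_x)$ with a Borel transition function $p_t$ and continuous paths on $[0,\infty)$. We require that, for each initial law $\mu$, it be strong Markov under $\PP_\mu$ for the usual augmentation $(\cF_t)$ of its natural filtration. The \emph{martingale dimension} $\dm(\mu)\in\{0,1,\ldots,\infty\}$ is the least number of orthogonal square-integrable martingales $M^i$ such that every square-integrable $(\cF_t)$-martingale has a representation \eqref{eq:rep}.

For a strongly local regular Dirichlet form, the \emph{AF-martingale dimension} is defined in the same way, with martingale additive functionals of finite energy in place of martingales \cite{Hi08,Hi10}.

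Let $Y$ be a continuous semimartingale in $\R^d$, and put $A=\sum_i\la Y^i\ra$. We call $Y$ \emph{nondegenerate} if the matrix $(d\la Y^i,Y^j\ra/dA)_{i,j}$ is invertible on a set of positive $dA\,d\PP$-measure. All filtrations satisfy the usual conditions.

A \emph{Peano continuum} $Z$ is a compact, connected, locally connected metric space. The components of its open subsets are open and arcwise connected. A \emph{graph in $Z$} consists of finitely many vertices and finitely many arcs joining them, whose interiors avoid the vertices and each other. Recall that a minor of a graph is obtained from a subgraph by contracting edges. We say that $Z$ \emph{excludes} a finite graph $H$ if no graph in $Z$ has $H$ as a minor. A general space excludes $H$ if it is homeomorphic to a subset of such a Peano continuum. For example, every subset of the plane embeds in a closed disc, and therefore excludes every nonplanar graph.

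Two arcs may meet in a complicated set. The next lemma lets us ignore this.

\begin{lem}\label{lem:graph}
Let $U_1,\ldots,U_n$ be connected open subsets of a Peano continuum $Z$, and let $p_i,q_i\in U_i$. There is a graph in $Z$ in which, for every $i$, the points $p_i$ and $q_i$ are vertices joined by a path lying in $U_i$.
\end{lem}
\begin{proof}
Suppose that $\Gamma$ serves for the indices less than $i$. Add $p_i,q_i$ as vertices and, if they differ, take an arc $\alpha\subset U_i$ from $p_i$ to $q_i$. The components of $\Gamma\cap U_i$ are path connected and open in $\Gamma$. Hence $\alpha$ meets finitely many of them, each in a compact set. Go to the last point of $\alpha$ in the component of $p_i$. Unless this is $q_i$, there is a first later point of $\alpha$ in $\Gamma$. Add the subarc between these two points as a new edge, subdividing $\Gamma$ as needed, and repeat with the component just reached. No component is used twice, so we arrive at $q_i$.
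\end{proof}

We write $B(y,r)$ for open Euclidean balls and $\|\cdot\|$ for the operator norm.

\section{Properties of quadratic variation measures}
In this section and the next, we assume the following.
\begin{itemize}
\item[$(*)$] $Z$ is a compact metric space, $(X_t)_{0\le t\le T}$ is a continuous adapted process in $Z$, and $f\colon Z\to\R^d$ is continuous, where $d\ge2$. The process $Y=f(X)$ is a nondegenerate semimartingale $Y_0+M+V$, where $M$ is a continuous square-integrable martingale and the total variation $|V|_T$ is integrable.
\end{itemize}
Define finite signed measures on $Z$ by
\[
\nu^{ij}(G)=\EE\int_0^T\mathbf 1_G(X_t)\,d\la Y^i,Y^j\ra_t .
\]
Fix a finite measure $\nu$ equivalent to $\sum_i\nu^{ii}$, and let $a=(d\nu^{ij}/d\nu)_{i,j}$. This matrix is $\nu$-integrable and nonnegative definite.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item $\nu(\det a>0)>0$.
\item If $N\subset\R^d$ is a Lebesgue null Borel set, then $\det a=0$ $\nu$-a.e.\ on $f^{-1}(N)$.
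\item If $\nu(G\cap\{\det a>0\})>0$ and $\eps>0$, then after an invertible linear change of $f$ we have $\nu(G\cap\{\|a-\Id\|\le\eps\})>0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Otherwise there is a Borel field $\xi$ of unit vectors with $a\xi=0$ $\nu$-a.e. Then $\int\xi(X)\cdot dM$ has zero quadratic variation, contrary to nondegeneracy.

(2) Let $\kappa=f_*\nu$ and $b=(d(f_*\nu^{ij})/d\kappa)_{i,j}$. It\^o's formula gives a constant $c$ such that
\[
\Bigl|\int\tr(b\,\nabla^2\ph)\,d\kappa\Bigr|\le c\,(\sup|\ph|+\sup|\nabla\ph|),\qquad\ph\in C_c^\infty(\R^d).
\]
For a nonnegative measure $\kappa$ and a nonnegative definite $b\in L^1(\kappa)$, such an inequality implies that $(\det b)^{1/d}\kappa$ is absolutely continuous \cite[Theorem~2.1]{BKR}. Thus there is a Borel field $\xi$ of unit vectors with $b\xi=0$ $\kappa$-a.e.\ on $N$. The integral of $(\xi\circ f)\cdot a(\xi\circ f)$ over $f^{-1}(N)$ then vanishes.

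(3) Choose a positive definite $a_0$ in the essential range of $a|_G$. Replace $f$ by $a_0^{-1/2}f$ and keep $\nu$.
\end{proof}

Let $\Lambda\ge1$. A \emph{$\Lambda$-barrier} is a continuous function $\Phi\colon\R^d\to[0,\infty)$ that is $C^2$ on $\{\Phi>0\}$ and satisfies
\[
\Delta\Phi\ge1,\qquad\|\nabla^2\Phi\|\le\Lambda\qquad\text{on }\{\Phi>0\}.
\]
A \emph{$\Lambda$-cap} is an open set $W\subset Z$, together with a $\Lambda$-barrier $\Phi$ such that $\Phi\circ f>0$ on $W$ and $\Phi\circ f=0$ on $\partial W$. Its \emph{size} is the largest of $\diam W$, $\sup_{f(W)}\Phi$ and $\sup_{f(W)}|\nabla\Phi|$. Let $N_\Lambda$ be the $G_\delta$ set of points that lie in $\Lambda$-caps of arbitrarily small size. The following is our key proposition.

\begin{prop}\label{prop:key}
$\nu\bigl(N_\Lambda\cap\{\|a-\Id\|\le1/(2d\Lambda)\}\bigr)=0$.
\end{prop}
\begin{proof}
Let $K$ be a nonempty compact subset of this set, and let $\delta>0$. Cover $K$ by caps $W_1,\ldots,W_n$ of size at most $\delta$, each meeting $K$, with barriers $\Phi_1,\ldots,\Phi_n$. The functions $\ph_l=\mathbf 1_{W_l}\,\Phi_l\circ f$ are continuous on $Z$. Let $\ph_0$ be a positive constant smaller than $\min_K\max_{l\ge1}\ph_l$, and put $u=\max_{0\le l\le n}\ph_l$. Then $0\le u\le\delta$. For $x\in Z$, let $l$ be the least index with $\ph_l(x)=u(x)$, and set
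\[
\xi(x)=\nabla\Phi_l(f(x)),\qquad\Theta(x)=\nabla^2\Phi_l(f(x)),
\]
both being zero if $l=0$. We claim that
\begin{equation}\label{eq:ito}
u(X_T)-u(X_0)\ge\int_0^T\xi(X_t)\cdot dY_t+\frac12\sum_{i,j}\int_0^T\Theta_{ij}(X_t)\,d\la Y^i,Y^j\ra_t .
\end{equation}
Every point has a neighborhood $U$ such that, for each $l\ge1$, either $\ph_l<\ph_0$ on $U$ or $\overline U\subset W_l$. While $X$ is in $U$, indices of the first kind play no role, and It\^o's formula applies to $\ph_l(X)=\Phi_l(Y)$ for the others. For continuous semimartingales $S,S'$, Tanaka's formula shows that
\[
d(S\vee S')-\mathbf 1_{\{S\ge S'\}}\,dS-\mathbf 1_{\{S<S'\}}\,dS'
\]
is the differential of a nondecreasing process. Repeated use of this fact proves \eqref{eq:ito} on stochastic intervals during which $X$ stays in $U$. Finitely many such sets $U$ cover $Z$. Cutting $[0,T]$ at the successive times when $X$ has moved a small fixed distance, we obtain \eqref{eq:ito}.

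Since $|\xi|\le\delta$, taking expectations gives
\[
\int_Z\tr(a\Theta)\,d\nu\le2\delta(1+\EE|V|_T).
\]
On $K$ the selected index is not $0$, so $\tr(a\Theta)\ge1-d\Lambda\|a-\Id\|\ge1/2$. Elsewhere $\tr(a\Theta)\ge-\Lambda\tr a$, and $\Theta=0$ outside the closed $\delta$-neighborhood $K_\delta$ of $K$. Therefore
\[
\tfrac12\nu(K)\le2\delta(1+\EE|V|_T)+\Lambda\int_{K_\delta\setminus K}\tr a\,d\nu .
\]
The right-hand side tends to zero with $\delta$. Inner regularity finishes the proof.
\end{proof}

For the rest of this section, let $d=3$. Let $L$ be the third coordinate axis. Three half-planes bounded by $L$ and meeting at equal angles cut $\R^3$ into open wedges $P_1,P_2,P_3$. Each wedge is invariant under translations along $L$. All cones below have their vertex at the origin.

\begin{lem}\label{lem:cones}
For each $k\in\N$, there exist $\Lambda\ge1$ and finite families $\cC_1,\cC_2,\cC_3$ of open cones with the following properties.
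\begin{enumerate}
\item $\overline C\subset P_i\cup\{0\}$ for $C\in\cC_i$.
\item For each $i$ and any set of at most $k$ nonzero vectors, some $C\in\cC_i$ contains none of them.
\item For each $C\in\cC:=\cC_1\cup\cC_2\cup\cC_3$, there is a $\Lambda$-barrier $\Phi_C$, homogeneous of degree two, such that $C^-:=\{\Phi_C>0\}$ is nonempty and has closure in $C\cup\{0\}$.
\end{enumerate}
\end{lem}
\begin{proof}
In suitable cylindrical coordinates, $r^{3/2}\sin(3\theta/2)$ is positive and harmonic in $P_i$ and vanishes on $\partial P_i$. Hence the first Dirichlet eigenvalue of $P_i\cap S^2$ is $\frac32\cdot\frac52=\frac{15}4$. Points of $S^2$ have zero capacity, so deleting $k$ given points does not change this eigenvalue. By exhaustion, there is a smooth domain $D$, whose closure lies in $P_i\cap S^2$ and avoids these points, with first eigenvalue $\lambda<4$. Let $\ph>0$ be its first eigenfunction, and let $\psi=\ph^{3/2}$, extended by zero. On $D$,
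\[
\Delta_{S^2}\psi+6\psi=\Bigl(6-\frac{3\lambda}2\Bigr)\ph^{3/2}+\frac34\ph^{-1/2}|\nabla\ph|^2\ge c>0,
\]
since $\nabla\ph\ne0$ on $\partial D$ by Hopf's lemma. Take $0<\eta<\min\{c/12,\max\psi\}$. Let $C$ be the open cone over $D$, and put
\[
\Phi_C(y)=\frac2c\,|y|^2\bigl(\psi(y/|y|)-\eta\bigr)^+ .
\]
Where $\Phi_C>0$, its Laplacian is at least $(2/c)(c-6\eta)\ge1$. Its Hessian is bounded there, because it is homogeneous of degree zero and $\{\psi\ge\eta\}$ is compact in $D$. The same cone serves for all nearby $k$-tuples of points. Compactness of $(S^2)^k$ now gives a finite family.
\end{proof}

For $x\in Z$, let $O(x,r)$ be the component of $f^{-1}(B(f(x),r))$ containing $x$.

\begin{prop}\label{prop:legs}
Assume $(*)$, with $d=3$ and $Z$ a Peano continuum, and let $\cC$ be as in Lemma~\ref{lem:cones}. After an invertible affine change of $f$, there exist $\rho_0>0$ and $x_1,x_2,\ldots\in Z$ such that:
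\begin{enumerate}
\item the values $y_j=f(x_j)$ are distinct points of $L\setminus\{0\}$ and converge to $0$;
\item for all $j$, $C\in\cC$ and $r>0$, some path in $f^{-1}(y_j+C^-)$ starts in $O(x_j,r)$ and ends at a point where $|f-y_j|>\rho_0$.
\end{enumerate}
\end{prop}
\begin{proof}
We first pass to a space in which a component with a small image is itself small. Put
\[
d_f(x,x')=\inf\{\diam f(S)\mid S\subset Z\text{ is connected and contains }x,x'\}.
\]
This is a pseudometric, and it is continuous by local connectedness. The associated metric space $\tilde Z$ is a continuous image of $Z$, hence a Peano continuum. The map $f$ descends to $\tilde Z$, and the image of $X$ satisfies $(*)$. Invertible linear changes of $f$ do not alter $\tilde Z$ as a topological space.

For open $U\subset\R^3$, each component of $f^{-1}(U)$ in $Z$ is open for $d_f$. Hence these components are exactly the preimages of the components $W$ of $f^{-1}(U)$ in $\tilde Z$, and $\diam W\le\diam f(W)$. Since (2) is a statement about such components, it suffices to prove the proposition for $\tilde Z$. We work there from now on, and define $\nu$ and $a$ there. Note that $O(x,r)$ contains the open ball of radius $r$ about $x$. By Lemma~\ref{lem:basic}, we may assume that $G=\{\|a-\Id\|\le1/(6\Lambda)\}$ has positive measure.

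Fix $C\in\cC$, $\rho\in(0,1]$ and $n\in\N$. Let $F_C(\rho,n)$ be the set of $x$ with the following property: every component of $f^{-1}(f(x)+C^-)$ that meets the open ball of radius $1/n$ about $x$ is mapped into $\overline{B(f(x),\rho)}$. A failure of this property is witnessed by a path, which is also a witness for all nearby $x$. Thus $F_C(\rho,n)$ is closed.

Split $F_C(\rho,n)$ into finitely many Borel sets $S$ of diameter less than $1/n$. For each of them, put
\[
S_0=\{x\in S\mid f(x)\notin f(S)+C^-\}.
\]
Since $C^-$ is open, the closure $N$ of $f(S_0)$ satisfies $N\cap(N+C^-)=\emptyset$. So $N$ has no density point and is Lebesgue null, and $\nu(G\cap S_0)=0$ by Lemma~\ref{lem:basic}(2). Each $x\in S\setminus S_0$ lies in a component $W$ of $f^{-1}(f(x')+C^-)$ for some $x'\in S$, and then $f(W)\subset\overline{B(f(x'),\rho)}$. With the barrier $\Phi_C(\cdot-f(x'))$, the set $W$ is a $\Lambda$-cap of size at most $c\rho$, where $c$ depends only on $\Phi_C$.

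It follows that almost every point of $G\cap\bigcap_m\bigcup_nF_C(1/m,n)$ belongs to $N_\Lambda$. This set is therefore null, by Proposition~\ref{prop:key}. The family $\cC$ is finite and $F_C(\rho,n)$ increases with $\rho$. Hence there are $\rho_0>0$ and a compact set $K\subset G$ of positive measure that misses $F_C(\rho_0,n)$ for all $C$ and $n$. Every point of $K$ has the property in (2). By Lemma~\ref{lem:basic}(2), $f(K)$ has positive volume, so some line parallel to $L$ meets it in an infinite compact set. Translating an accumulation point of this set to the origin, we obtain (1).
\end{proof}

\section{Construction of minors}
\begin{prop}\label{prop:three}
If $(*)$ holds with $d=3$ and $Z$ is a Peano continuum, then $Z$ excludes no finite graph.
\end{prop}
\begin{proof}
Every finite graph is a minor of a complete bipartite graph $K_{h,h}$. Fix $h\ge2$, apply Lemma~\ref{lem:cones} with $k=2h$, and take $\rho_0,x_j,y_j$ from Proposition~\ref{prop:legs}. Put
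\[
R(\rho,j,C)=y_j+\bigl(C\cap B(0,2\rho)\bigr).
\]
This open set lies in $P_i$ when $C\in\cC_i$.

\smallskip
\emph{Step 1: common endpoints.} Let $0<\rho\le\rho_0$ and let $J\subset\N$ be infinite. We claim that there are an infinite $J'\subset J$ and points $z_C\in Z$, $C\in\cC$, such that
\begin{equation}\label{eq:hub}
\begin{gathered}
\text{for all $j\in J'$, $C\in\cC$ and $r>0$, the point $z_C$ lies in}\\
\text{a component of $f^{-1}(R(\rho,j,C))$ that meets $O(x_j,r)$.}
\end{gathered}
\end{equation}
It suffices to treat one cone at a time. For $j\in J$ and $n>1/\rho$, take the path of Proposition~\ref{prop:legs} with $r=1/n$, and stop it when $|f-y_j|$ first equals $\rho$. Let $z_j$ be a subsequential limit of the endpoints as $n\to\infty$. Then $f(z_j)-y_j$ has norm $\rho$ and lies in $\overline{C^-}$, hence in $C$. The component of $z_j$ in $f^{-1}(R(\rho,j,C))$ is open, so it contains the stopped paths for infinitely many $n$. It therefore meets every $O(x_j,r)$.

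Pass to a subsequence along which $z_j$ converges to a point $z_C$. Since $y_j\to0$, the value $f(z_C)$ has norm $\rho$ and lies in $\overline{C^-}$. For all large $j$ in the subsequence, a fixed small connected neighborhood of $z_C$ contains $z_j$ and is mapped into $R(\rho,j,C)$. This proves \eqref{eq:hub}.

\smallskip
\emph{Step 2: separated scales.} Put $J_0=\N$. For $l=1,\ldots,h$, we choose a radius $\rho_l$, an infinite set $J_l\subset J_{l-1}$ and an $h$-element set $I_l\subset J_l$ as follows. First take $\rho_l\in(0,\rho_0]$ so small that
\begin{equation}\label{eq:scales}
B(0,3\rho_l)\cap(y_j+\overline C)=\emptyset\qquad(j\in I_1\cup\cdots\cup I_{l-1},\ C\in\cC).
\end{equation}
This is possible because $\overline C\cap L=\{0\}$. Apply Step~1 with $\rho=\rho_l$ and $J=\{j\in J_{l-1}\mid|y_j|<\rho_l\}$, obtaining $J_l$ and points $z_{l,C}$. Then choose any $h$-element set $I_l\subset J_l$. By \eqref{eq:scales}, the sets $I_l$ are disjoint. Put $I=\bigcup_lI_l$.

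Fix $C_*\in\cC_3$. We use the triples $(l,j,C)$ of the following two kinds:
\begin{itemize}
\item[(a)] $l<h$ and $j\in I_l\cup I_{l+1}$, with $C\in\cC_1$ for odd $l$ and $C\in\cC_2$ for even $l$;
\item[(b)] $l\le h$, $j\in I_l$ and $C=C_*$.
\end{itemize}
If two triples differ in kind or in the index $l$, their regions $R(\rho_l,j,C)$ are disjoint. Indeed, either the regions lie in different wedges, or \eqref{eq:scales} applies with the larger index $l$, whose region lies in $B(0,3\rho_l)$.

Using $\overline C\cap L=\{0\}$ again, choose $r>0$ so small that the balls $B(y_j,r)$, $j\in I$, are disjoint and
\begin{equation}\label{eq:balls}
B(y_j,r)\cap(y_{j'}+C)=\emptyset\qquad(j,j'\in I,\ j\ne j',\ C\in\cC).
\end{equation}

\smallskip
\emph{Step 3: the graph.} By \eqref{eq:hub} and Lemma~\ref{lem:graph}, there is a graph $\Gamma$ in $Z$ that contains two paths for each of our triples. The first, denoted by $\pi(l,j,C)$, lies in $f^{-1}(R(\rho_l,j,C))$ and joins $z_{l,C}$ to a point of $O(x_j,r)$. The second lies in $O(x_j,r)$ and joins that point to $x_j$. Let $T_j$ be the union of the second paths with index $j$. Let $\Gamma_l$ and $\Gamma_l'$ be the unions of the paths $\pi(l,j,C)$ with index $l$, of kinds (a) and (b) respectively.

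The subgraphs $\Gamma_1,\ldots,\Gamma_{h-1},\Gamma'_1,\ldots,\Gamma'_h$ are pairwise disjoint by Step~2. The subgraphs $T_j$ are connected and pairwise disjoint. By \eqref{eq:balls}, the path $\pi(l,j,C)$ meets $T_j$ and no other $T_{j'}$. In particular, $z_{l,C_*}$ lies in no $T_j$, since it lies on paths with two different indices $j$. Contract each $T_j$ to a vertex $t_j$.

\smallskip
\emph{Step 4: the minor.} Let $l<h$, and let $S$ be a set of fewer than $h$ vertices in the image of $\Gamma_l$. Choose $j\in I_l$ and $j'\in I_{l+1}$ with $t_j,t_{j'}\notin S$. For an uncontracted vertex $s\in S$ we have $f(s)\notin L$, so the vectors $f(s)-y_j$ and $f(s)-y_{j'}$ are nonzero. By Lemma~\ref{lem:cones}(2), some cone $C$ allowed in (a) contains none of these vectors. Then $\pi(l,j,C)\cup\pi(l,j',C)$ connects $t_j$ to $t_{j'}$ and avoids $S$.

By Menger's theorem \cite{Di}, the image of $\Gamma_l$ contains $h$ disjoint paths from $\{t_j\mid j\in I_l\}$ to $\{t_j\mid j\in I_{l+1}\}$. Both sets have exactly $h$ elements. We can thus concatenate these paths over $l$ into $h$ disjoint paths $Q_1,\ldots,Q_h$, each of which contains one vertex of $\{t_j\mid j\in I_l\}$ for every $l$.

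Finally, let $Q'_l$ be the union over $j\in I_l$ of the parts of $\pi(l,j,C_*)$ that precede the first vertex in $T_j$. This subgraph is connected, since all these parts contain $z_{l,C_*}$. It is adjacent to $t_j$ for every $j\in I_l$, hence to every $Q_i$. The $2h$ subgraphs $Q_i$ and $Q'_l$ are disjoint. Contracting them exhibits $K_{h,h}$ as a minor of $\Gamma$.
\end{proof}

We turn to $d=2$. A point has \emph{order at most $k$} if it has arbitrarily small open neighborhoods with at most $k$ boundary points. It has \emph{infinite order} if this holds for no $k\in\N$.

\begin{prop}\label{prop:two}
If $(*)$ holds with $d=2$ and $Z$ is a Peano continuum, then $Z$ has uncountably many points of infinite order and excludes no planar graph.
\end{prop}
\begin{proof}
Suppose that only countably many points have infinite order. Let $Z_k$ be the $G_\delta$ set of points of order at most $k$. By Lemma~\ref{lem:basic}, $\nu(Z_k\cap\{\det a>0\})>0$ for some $k\ge1$. Put $\eps=e^{-2k-6}$ and $\Lambda=2+k\eps^{-2}$. We may assume that $G=Z_k\cap\{\|a-\Id\|\le1/(4\Lambda)\}$ has positive measure. Fix a countable family of open sets $U$ with $\#\partial U\le k$ that contains arbitrarily small neighborhoods of each point of $Z_k$. By Lemma~\ref{lem:basic}(2), almost every $x\in G$ satisfies $f(x)\notin f(\partial U)$ for all these $U$.

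Fix such an $x$ and a member $U\ni x$ of the family. Identify $\R^2$ with $\mathbb C$, and let $P=f(\partial U)-f(x)$. For $r>0$ with $r\le|p|$ for all $p\in P$, we use the Weierstrass factors $(1-w)e^w$ to define
\[
\Psi(z)=r^2+|z|^2+\sum_{p\in P}|p|^2\Bigl(\log\Bigl|1-\frac zp\Bigr|+\operatorname{Re}\frac zp\Bigr).
\]
Since $\log|1-w|+\operatorname{Re}w\le|w|^2/2$, each summand is at most $|z|^2/2$. If $|z-p|\le\eps|p|$ for some $p\in P$, then $|z|\le2|p|$ and
\[
\Psi(z)\le|p|^2\bigl(1+4+2(k-1)+\log\eps+2\bigr)<0 .
\]
Consequently, on $\{\Psi>0\}$ we have
\[
\Delta\Psi=4,\qquad\|\nabla^2\Psi\|\le\Lambda,\qquad|\nabla\Psi|\le2|z|+(1+\eps^{-1})\sum_{p\in P}|p| .
\]
Thus $\Phi=\Psi(\cdot-f(x))^+$ is a $\Lambda$-barrier that vanishes on $f(\partial U)$, and $U\cap\{\Phi\circ f>0\}$ is a $\Lambda$-cap containing $x$. Its size tends to zero with $r$ and $\diam U$. So almost every point of $G$ is in $N_\Lambda$, which contradicts Proposition~\ref{prop:key}.

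For the second assertion, fix $m\ge2$ and put $n=3m$. By the $n$-arc theorem of Menger and N\"obeling \cite[\S51]{Kur}, a point $x$ of infinite order in a Peano continuum is the common endpoint of $n$ otherwise disjoint arcs. From a countable base of connected open sets, choose disjoint neighborhoods $D_1,\ldots,D_n$ of their other endpoints, with $x\notin\overline{D_i}$. There are only countably many choices, so $m$ distinct points $x_1,\ldots,x_m$ share the same one. Denote their arcs by $\alpha_{j,i}$, and fix $z_i\in D_i$.

Take disjoint connected open neighborhoods $O_j$ of $x_j$ that miss all $D_i$. Take them so small that, for each $j'\ne j$, the set $\overline{O_j}$ meets at most one of the arcs $\alpha_{j',i}$. Remove a short initial piece of $\alpha_{j,i}$, so that it starts at a point $w_{j,i}\in O_j$. For fixed $j$, these arcs now have disjoint connected open neighborhoods $U_{j,i}$, at most one of which meets any given $O_{j'}$ with $j'\ne j$.

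Lemma~\ref{lem:graph} gives a graph containing paths $\pi_{j,i}\subset U_{j,i}\cup D_i$ from $z_i$ to $w_{j,i}$, and paths in $O_j$ from $w_{j,i}$ to $x_j$. For each $j$, contract the union of the latter paths to a vertex $t_j$. For $j\ne j'$, each of the $n$ sets $\pi_{j,i}\cup\pi_{j',i}$ connects $t_j$ to $t_{j'}$, and any other vertex lies in at most three of them. Hence $t_j$ and $t_{j'}$ cannot be separated by fewer than $m$ other vertices.

Suppose that the contracted graph had a tree-decomposition with all bags of size less than $m$ (see \cite{Di}). The bags containing $t_j$ form a subtree. Any two of these subtrees meet, since otherwise the intersection of two adjacent bags between them would separate the corresponding vertices. Pairwise intersecting subtrees have a common node, so one bag contains all $m$ vertices $t_j$, which is absurd. Thus graphs in $Z$ have unbounded tree-width. By the theorem of Robertson and Seymour~\cite{RS}, the graphs without a given planar minor have bounded tree-width. The assertion follows.
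\end{proof}

\section{Martingale dimension}
For a state space $E$, consider the following conditions, in which the graph may depend on the point.
\begin{itemize}
\item[(E$_2$)] All but countably many points of $E$ have a neighborhood that excludes a finite graph.
\item[(E$_1$)] All but countably many points of $E$ have a neighborhood that excludes a finite planar graph.
\end{itemize}
Every Borel subset of a second countable surface satisfies (E$_2$). We first remove the continuity and integrability assumptions in $(*)$.

\begin{thm}\label{thm:semi}
Let $n\in\{1,2\}$, and let $E$ satisfy {\rm(E$_n$)}. Let $X$ be a continuous adapted process in $E$, and let $f\colon E\to\R^{n+1}$ be a Borel map such that $Y=f(X)$ is a continuous semimartingale. Then, with $A=\sum_i\la Y^i\ra$, the matrix $(d\la Y^i,Y^j\ra/dA)_{i,j}$ has rank at most $n$, $dA\,d\PP$-a.e.
\end{thm}
\begin{proof}
Suppose that the set $\mathcal R$ of $(t,\omega)$ where the matrix is invertible has positive measure. By the occupation times formula, $dA$ does not charge the times at which $Y$ lies in a fixed countable set. Apart from a countable set, $E$ is covered by countably many open sets that exclude a graph as in (E$_n$). Hence there are such an open set $U$ and rationals $q<q'$ for which the event
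\[
\Omega_0=\Bigl\{X([q,q'])\subset U,\ \int_q^{q'}\mathbf 1_{\mathcal R}\,dA>0\Bigr\}
\]
has positive probability.

Let $\hat E$ be a Polish space containing $E$ as a Borel subset. The paths in $C([q,q'],\hat E\times\R^{n+1})$ that stay in the graph of $f|_U$ form a coanalytic set, which is universally measurable. This set carries the law of $(X,Y)|_{[q,q']}$ given $\Omega_0$, so it has a compact subset of positive measure. The points visited by the paths of that subset form a compact subset of the graph of $f|_U$. Its projection $K\subset U$ is compact, and $f|_K$ is continuous because its graph is compact. Moreover, $\Omega_0\cap\{X([q,q'])\subset K\}$ has positive probability.

Start the process at time $q$ and condition on $X_q\in K$. Stop it at time $q'$, or on leaving $K$, or when the quadratic variation and the variation of the drift accumulated since $q$ add up to a given constant. If the constant is large, the image of the resulting $K$-valued process is still nondegenerate. Embed $U$ in a Peano continuum $Z$ that excludes the graph in question, and extend $f|_K$ continuously to $Z$ by Tietze's theorem. Then $(*)$ holds with $d=n+1$. This contradicts Proposition~\ref{prop:three} if $n=2$, and Proposition~\ref{prop:two} if $n=1$.
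\end{proof}

Now let $X$ be a diffusion with initial law $\mu$. By a \emph{potential} we mean a function $u=R_\alpha g=\int_0^\infty e^{-\alpha t}p_tg\,dt$, where $\alpha>0$ and $g$ is bounded and continuous. Potentials are Borel, but need not be continuous. The next lemma is essentially contained in \cite{KW,DV}. We include the proof to show that it needs no further regularity.

\begin{lem}\label{lem:rank}
For each potential $u$, the process $u(X)$ is a continuous semimartingale. If $\dm(\mu)>n$, then there are potentials $u_1,\ldots,u_{n+1}$ such that $(u_1,\ldots,u_{n+1})(X)$ is nondegenerate.
\end{lem}
\begin{proof}
The process $e^{-\alpha t}u(X_t)+\int_0^te^{-\alpha s}g(X_s)\,ds$ is predictable, since $X$ is continuous. By the strong Markov property, it agrees at every bounded stopping time with the c\`adl\`ag martingale closed by $\int_0^\infty e^{-\alpha s}g(X_s)\,ds$. By the section theorem, the two processes are indistinguishable. A predictable martingale is continuous. Hence
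\[
M^u_t=u(X_t)-u(X_0)-\int_0^t(\alpha u-g)(X_s)\,ds
\]
is a continuous martingale.

Let $N$ be an $L^2$-bounded martingale with $N_0=0$ that is orthogonal to every $M^u$. Integration by parts shows that $N_te^{-\alpha t}u(X_t)+\int_0^tN_se^{-\alpha s}g(X_s)\,ds$ is a martingale. Therefore
\[
\EE\Bigl[\int_0^\infty e^{-\alpha t}N_{s+t}\,g(X_{s+t})\,dt\Bigm|\cF_s\Bigr]=N_sR_\alpha g(X_s).
\]
Uniqueness of Laplace transforms gives $\EE[N_{s+t}g(X_{s+t})\mid\cF_s]=N_sp_tg(X_s)$, first for continuous and then for Borel bounded $g$. Iterating, we find that $N_\infty$ is orthogonal to all products $\prod_ig_i(X_{t_i})$, so $N=0$. Since $L^2(\PP_\mu)$ is separable, some sequence $M^{u_1},M^{u_2},\ldots$ generates, by stochastic integration, all square-integrable martingales vanishing at time zero.

Successive orthogonalization gives orthogonal generators $N^1,N^2,\ldots$. Write $d\la N^j\ra=q_j\,dA$, with a common continuous increasing process $A$ and predictable densities $q_j$. The rank of $(d\la M^{u_i},M^{u_j}\ra/dA)_{i,j\le m}$ is the number of $j\le m$ with $q_j>0$. Suppose that no $n+1$ potentials give a nondegenerate process. Then, almost everywhere, at most $n$ of the $q_j$ are positive. For sufficiently small constants $c_j>0$, the martingales
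\[
\sum_jc_j\int\mathbf 1_{\{j\text{ is the $i$th index with }q_j>0\}}\,dN^j,\qquad i=1,\ldots,n,
\]
are square integrable and orthogonal, and they generate every $N^j$. Thus $\dm(\mu)\le n$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $n\in\{1,2\}$, and let $E$ satisfy {\rm(E$_n$)}.
\begin{enumerate}
\item Every diffusion on $E$ has $\dm(\mu)\le n$ for every initial law $\mu$.
\item If $E$ is locally compact, every strongly local regular Dirichlet form on $E$ has AF-martingale dimension at most $n$.
\end{enumerate}
In particular, both dimensions are at most two when $E$ is a subset of the plane or of a surface.
\end{thm}
\begin{proof}
Assertion (1) follows from Theorem~\ref{thm:semi} and Lemma~\ref{lem:rank}.

For (2), let $(\cE,\mathcal D)$ be such a form on $L^2(E,m)$. After an exceptional set is deleted, its Hunt process is a diffusion in the one-point compactification of $E$ \cite[Section~4.5]{FOT}. Adding one point does not affect (E$_n$). The potentials $u=R_1g$ with $g\in C_c(E)$ are dense in $\mathcal D$, and $\la M^u\ra$ has the energy measure $\mu_{\la u\ra}$ as its Revuz measure \cite[Section~5.2]{FOT}. Take a dense sequence $(u_i)$ of these potentials. Choose $c_i>0$ so that $\sigma=\sum_ic_i\mu_{\la u_i\ra}$ is finite.

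By \cite[Proposition~2.10 and Theorem~3.4]{Hi10}, the AF-martingale dimension is the $\sigma$-essential supremum of the ranks of the finite principal submatrices of $z=(d\mu_{\la u_i,u_j\ra}/d\sigma)_{i,j}$. If it exceeds $n$, some principal submatrix of size $n+1$ is invertible on a set $G$ with $\sigma(G)>0$. Let $A$ be the positive continuous additive functional with Revuz measure $\sigma$, and let $\mu$ be a probability measure equivalent to $m$. By the Revuz correspondence,
\[
d\la M^{u_i},M^{u_j}\ra=z_{ij}(X)\,dA\qquad\text{and}\qquad\EE_\mu\int_0^\infty\mathbf 1_G(X)\,dA>0 .
\]
The corresponding $n+1$ potentials thus give a nondegenerate semimartingale, contrary to Theorem~\ref{thm:semi}.
\end{proof}

\begin{rem}
A connected post-critically finite self-similar set is a Peano continuum. Apart from its countably many vertices, each point has order at most $\#V_0$, where $V_0$ is the boundary of the self-similar structure. Using the first assertion of Proposition~\ref{prop:two} in the proof of Theorem~\ref{thm:semi}, we obtain the bound one on these sets. This recovers the upper bounds of \cite{Ku,Hi08}.
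\end{rem}

\section{Concluding remarks}
Neither bound in Theorem~\ref{thm:main} can be lowered. The line excludes a triangle, and linear Brownian motion has martingale dimension one. The plane excludes \emph{every} nonplanar graph, and planar Brownian motion has martingale dimension two. Thus planarity of the excluded graph is exactly what separates the two cases. The next proposition shows that some exclusion is needed, and that topological dimension cannot replace it.

\begin{prop}\label{prop:sharp}
\begin{enumerate}
\item For each $n\in\N\cup\{\infty\}$, there is a diffusion on $\R^3$ with $\sup_\mu\dm(\mu)=n$.
\item For each $n\in\N$, there is a strongly local regular Dirichlet form of AF-martingale dimension $n$ on a one-dimensional continuum in $\R^3$.
\end{enumerate}
\end{prop}
\begin{proof}
We use two facts about separable metric spaces \cite{En}. A finite union of closed sets of dimension at most $k$ has dimension at most $k$. Every space of dimension at most one embeds in $\R^3$.

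(1) Let $S$ be the set of points of $\R^n$ (of $\R^\N$ if $n=\infty$) with at most one rational coordinate. It is a $G_\delta$ set. For rational $q$, the set $S\cap\{x_i=q\}$ is zero-dimensional, since the other coordinates of its points are irrational. Hence boxes defined by finitely many rational bounds have zero-dimensional boundaries in $S$, and $\dim S\le1$. So $S$ is homeomorphic to a subset of $\R^3$, which is Borel because $S$ is Polish. Planar Brownian motion does not hit points, so $n$ independent Brownian motions started at a point of $S$ never leave $S$. Transport this diffusion to $\R^3$, and make all remaining points traps. The embedding does not change the natural filtration, which has martingale dimension $n$.

(2) Let $K\subset[0,1]$ be a Cantor set that is the support of the restriction of Lebesgue measure to it. Put
\[
S_i=\{x\in[0,1]^n\mid x_j\in K\text{ for all }j\ne i\},\qquad S=S_1\cup\cdots\cup S_n .
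\]
Then $S$ is a one-dimensional continuum, so it embeds in $\R^3$. Lebesgue measure on $S$ has full support. For restrictions to $S$ of functions in $C^1(\R^n)$, define
\[
\cE(u,v)=\sum_{i=1}^n\int_{S_i}\partial_iu\,\partial_iv\,dx .
\]
Each term is closable in $L^2(S,dx)$, by integration by parts along the segments that make up $S_i$. The closure is a strongly local regular Dirichlet form. On $K^n$, the coordinate functions satisfy $d\mu_{\la x_i,x_j\ra}=2\delta_{ij}\,dx$, so their matrix of energy densities has rank $n$ there. By the chain rule, no family of $C^1$ functions has larger rank. The assertion follows from the result of \cite{Hi10} quoted above.
\end{proof}

We end with a consequence for differentiable structures. Murugan~\cite{Mu} proved that, under two-sided Gaussian heat kernel bounds, the AF-martingale dimension equals Cheeger's analytic dimension. By Theorem~\ref{thm:main}, a space with such bounds has analytic dimension at most two whenever it satisfies (E$_2$), in particular whenever it is homeomorphic to a subset of a surface. For these spaces, this gives the dimension bound of \cite{DK} with no hypothesis on blow-ups. It does not give the rectifiability that is also proved there. The examples of Proposition~\ref{prop:sharp} move only on thin subsets of $\R^3$. They leave open whether the dimension can exceed three on a topological three-manifold with Gaussian heat kernel bounds; compare the questions in \cite{DK}.

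\end{document}
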